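# Distribution-Free Conditional Prediction in Measurement Error Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the prediction of a response $Y$ from $W=X+U$, where the distribution of the error $U$ is known and that of $(X,Y)$ is arbitrary. Without measurement error, no informative prediction set can guarantee coverage conditional on a continuous covariate. We show that measurement error removes this impossibility. We construct prediction sets that have at least the nominal coverage conditional on every value of $W$, at every sample size and under every distribution of $(X,Y)$, and whose length converges to the smallest possible length. Under a mild identifiability condition, such sets exist if and only if the error has a bounded, almost everywhere continuous density. We also determine the price of the guarantee. For normal error in dimension $d$, the optimal excess length is asymptotic to an explicit constant times $(\log n)^{d/2}/n$. For ordinary smooth error of order $\beta>d$, it is of order $n^{-\beta/(\beta+d)}$.

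## 1 Introduction

Prediction from a covariate measured with error has long been regarded as hard. Suppose we observe independent copies $(W_i,Y_i)$, $i=1,\dots,n$, of $(W,Y)$, where $W=X+U$, and wish to predict $Y_{n+1}$ from $W_{n+1}$. The distribution of $Y$ given $W$ involves the unknown distribution of $X$, which under normal error can be estimated only at a logarithmic rate (Carroll and Hall, 1988). Point prediction has been studied by Carroll, Delaigle and Hall (2009) and, in high dimensional Gaussian linear models, by Dang, Patil and Rinaldo (2026).

Our starting point is Jiang and Ma (2024). They assume a parametric model for $Y$ given $X$ and construct an interval of constant length whose coverage, averaged over $W_{n+1}$, tends to $1-\alpha$. Han et al. (2026) develop this approach for censored covariates. Jiang and Ma leave open how to proceed without a parametric model, and how to obtain the smallest prediction set.

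What one would like is the smallest set $C_n(w)$ satisfying

$$
\mathrm{pr}\{Y_{n+1}\in C_n(W_{n+1})\mid W_{n+1}=w\}\ge 1-\alpha \tag{1}
$$

for every $w$, with no model at all. Here a second obstacle appears. If (1) is required under all distributions of the observed pair, then $C_n(w)$ has infinite expected length at almost every nonatomic $w$ (Vovk, 2012; Lei and Wasserman, 2014; Barber et al., 2021). Existing methods therefore weaken the conditioning (Gibbs, Cherian and Candès, 2025; Hore and Barber, 2025), or approximate the conditional target under smoothness assumptions on the unknown distribution (Guan, 2023; Conrad et al., 2026; Zhang, Ma and Zhu, 2026).

In this work we show that both obstacles can be overcome. The known error distribution restricts the distribution of $(W,Y)$ enough to make (1) attainable, although that of $(X,Y)$ is unrestricted and is never estimated. We construct a set satisfying (1) for every $n$ (Sections 3.1 and 3.2), characterize the error distributions for which such a set can be asymptotically smallest (Section 3.3), and find the least possible variability of its coverage (Section 3.4). We then find the least possible excess length, with its exact constant under normal error (Section 4). To our knowledge, this is the first informative finite sample guarantee of the form (1) in a measurement error model with no assumption on $(X,Y)$.

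Several ingredients have precedents. Delaigle, Hall and Müller (2007) and Carroll, Delaigle and Hall (2009) use the smoothing effect of the error to obtain fast rates in point prediction, and nearly parametric estimation of normal mixture densities is classical (see Kim, 2014). Hore and Barber (2025) observe that conditioning on a noisy copy of a covariate is a covariate shift, to which weighted conformal prediction (Tibshirani et al., 2019) applies. Their weights require the true $X_i$, which we do not observe. Ignatiadis and Wager (2022) give confidence intervals for ratios of linear functionals of a mixing distribution. Our one-sided weights are in the spirit of Beurling–Selberg approximation (Vaaler, 1985), our calibration rests on Wald's identities, and our lower bounds adapt the two-point arguments of Chapman and Robbins (1951) and Brown and Low (1996).

## 2 Model and problem formulation

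### 2.1 Model and goal

Let $(X,Y)\in\mathbb R^d\times\mathbb R$ have an arbitrary distribution $P$. Let $W=X+U$, where $U$ is independent of $(X,Y)$ and has a known characteristic function $\varphi$. The observations are $O_i=(W_i,Y_i)$, $i=1,\dots,n$. Fix $\alpha\in(0,1)$ and write $\tau=1-\alpha$. Let $P_w$ be the conditional distribution of $Y$ given $W=w$, and let $|A|$ be the Lebesgue measure, or length, of $A$.

A *rule* is a set $C_n(w)\subset\mathbb R$ computed from $w$, the observations and independent random numbers, with $I\{y\in C_n(w)\}$ jointly measurable. Its realized coverage is $\Pi_n=P_w\{C_n(w)\}$, so (1) reads $E\Pi_n\ge\tau$. The rule is *valid* if, under every $P$, this holds for almost every $w$ with respect to the distribution of $W$.

When $U$ has a bounded density $k$, we fix a version of $k$ and set

$$
f_W(w)=E\,k(w-X),\qquad P_w(A)=E\{k(w-X)I(Y\in A)\}/f_W(w). \tag{2}
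$$

The rule is *valid at $w$* if $E\Pi_n\ge\tau$ under every $P$ with $f_W(w)>0$. A rule that is valid at every $w$ is valid.

If $Y$ has a density, then $P_w$ has a density $q=q_w$. Let

$$
V_w(u)=\inf\{|A|:P_w(A)\ge u\}.
$$

This function is convex, and finite for $u<1$. The value $V_w(\tau)$ is the length of the smallest prediction set available to someone who knows $P$. A sequence of rules is *consistent* if $|C_n(W_{n+1})|-V_{W_{n+1}}(\tau)\to0$ in probability under every $P$ for which $Y$ has a density.

**Remark 1.** It is enough to know one independent component of the error, since the rest can be absorbed into $X$. For normal error, a positive lower bound on the variance suffices. Error free covariates $Z$ may enter the score introduced below. Proposition 1 then holds with $(Y,Z)$ in place of $Y$, with coverage conditional on $W$.

### 2.2 Two families of errors

For rates of convergence we use two families. Both have bounded continuous densities.

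**(N)** $U\sim N(0,\sigma^2I_d)$. We put $h=\sigma(2\log n)^{-1/2}$ and

$$
D_n=\frac{\mathrm{vol}\{t:|t|\le 1/h\}}{(2\pi)^d}=\frac{(\log n)^{d/2}}{\Gamma(1+d/2)\,(2\pi\sigma^2)^{d/2}}.
$$

**(OS)** For some $\beta>d$ and $c_1,c_2>0$, we have $|\varphi(t)|\ge c_1(1+|t|)^{-\beta}$ and $|\partial^j\varphi(t)|\le c_2(1+|t|)^{-\beta-|j|}$ for all multi-indices with $|j|\le d+1$. We put $h=n^{-1/(\beta+d)}$. Examples with $d=1$ are Laplace error ($\beta=2$) and gamma error with shape $\beta>1$.

## 3 Performing conditional prediction

### 3.1 Conditional prediction is a one-sided estimating equation problem

Suppose $k$ is bounded, fix $w$, and write $f=f_W(w)>0$. Let $r:\mathbb R\to[0,1]$ be a score, which may depend on $w$. We look for a set $\{y:r(y)\le\widehat\zeta\}$. With $F(t)=P_w(r\le t)$, the requirement is $EF(\widehat\zeta)\ge\tau$.

By (2), the natural weight of the $i$th observation is $k(w-X_i)$. This is unobserved, but it can be bounded in expectation from both sides. Call bounded functions $K^-,K^+$ a *bracket* if

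$$
K^-*k\le k\le K^+*k\quad\text{everywhere}.
$$

They may take negative values. Let $B=\max\|K^\pm\|_\infty$, so that $f\le B$. Define the gap $\Delta=E(K^+-K^-)(w-W)$ and

$$
\psi(O,t)=\alpha K^-(w-W)I\{r(Y)\le t\}-\tau K^+(w-W)I\{r(Y)>t\},\qquad \mu(t)=E\psi(O,t).
$$

Since $E\{K^\pm(w-W)\mid X,Y\}=(K^\pm*k)(w-X)$, under every $P$ we have

$$
\mu(t)\le f\{F(t)-\tau\}\le\mu(t)+\Delta. \tag{3}
$$

It therefore suffices to achieve $E\mu(\widehat\zeta)\ge0$. A lower confidence band for $\mu$ would overcover by at least order $n^{-1/2}$, which is far from optimal. We instead arrange for the error in estimating $\mu$ to be a martingale in $t$, and take $\widehat\zeta$ to be a stopping time.

### 3.2 Estimation of $\zeta$ and its properties

For $n<5$ return $\mathbb R$. Otherwise choose an integer $1\le m\le n/5$ and split the sample into blocks $\mathcal I_0,\mathcal I_1,\mathcal I_2,\mathcal I_3$ of sizes $m$, $m$, $2m$ and $N=n-4m$. The score may be fitted on $\mathcal I_0$ in any way. Let $\bar\psi_j(t)$ be the average of $\psi(O_i,t)$ over $\mathcal I_j$, and put

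$$
\ell=2+\log(n/\alpha),\qquad \eta=B\ell/\sqrt m,\qquad \rho=\eta e^{-\ell^2/8}.
$$

1. If $\bar\psi_1(1)<4\eta$, return $\mathbb R$. Otherwise let $\zeta_0=\min\{t\in[0,1]:\bar\psi_1(t)\ge-4\eta\}$.
2. Draw $J\sim\mathrm{Poisson}(m)$. If $J>2m$, return $\mathbb R$. Otherwise, summing over the first $J$ observations of $\mathcal I_2$, form
$$
G(t)=\bar\psi_3(\zeta_0)-\rho+m^{-1}\sum_i\{\psi(O_i,t)-\psi(O_i,\zeta_0)\},\qquad \zeta_0\le t\le1 .
$$
3. Let $\zeta_1$ be the first $t\ge\zeta_0$ with $G(t)\ge-B/m$, and $\zeta_2$ the first with $G(t)\ge\eta$. Each equals 1 if there is no such $t$.
4. Let $p=G(\zeta_1)_-/\{\eta+G(\zeta_1)_-\}$, where $x_-=\max(-x,0)$. Take $\widehat\zeta=\zeta_2$ with probability $p$ and $\widehat\zeta=\zeta_1$ otherwise. Return $C_n(w)=\{y:r(y)\le\widehat\zeta\}$.

Step 1 declines to predict where the data are too sparse, and otherwise starts slightly below the root of $\mu$. Step 4 removes most of the mean overshoot of $G$, which would otherwise affect the optimal constant.

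**Proposition 1.** *For every $n$, every bracket and every score, this rule is valid at every $w$.*

To describe its accuracy, define

$$
\mathcal T=\{t:f|F(t)-\tau|\le5\eta+\Delta\},\qquad \Sigma(T)=E\big[(\alpha K^-+\tau K^+)^2(w-W)\,I\{r(Y)\in T\}\big],
$$

$$
v=N^{-1}\sup_{t\in\mathcal T}E\psi(O,t)^2+m^{-1}\Sigma(\mathcal T).
$$

**Proposition 2.** *Let the score be fixed, let $r(Y)$ have no atoms, and suppose $\min(\alpha,\tau)f\ge\Delta+6\eta$. There is a universal constant $c$ such that*

$$
\mathrm{pr}(f|\Pi_n-\tau|>5\eta+\Delta)\le ce^{-\ell^2/8}, \tag{4}
$$

$$
f(E\Pi_n-\tau)\le\Delta+Bm^{-3/2}+cBe^{-\ell^2/32}, \tag{5}
$$

$$
f\{E(\Pi_n-\tau)^2\}^{1/2}\le v^{1/2}+(3B\eta/m)^{1/2}+\Delta+cBe^{-\ell^2/32}. \tag{6}
$$

The proofs are in Appendices A.1 and A.2. For a fitted score, Proposition 2 applies conditionally on $\mathcal I_0$. Note that $e^{-\ell^2/32}$ decays faster than any power of $n$.

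### 3.3 The errors that permit conditional prediction

**Theorem 1.**

*(a) Suppose $U$ has a bounded, almost everywhere continuous density, and the zero set of $\varphi$ has empty interior. Then there is a consistent sequence of rules, each of which is valid at every $w$.*

*(b) If $U$ has no bounded, almost everywhere continuous density, then no sequence of valid rules is consistent.*

*(c) If $U$ has no bounded density, then every valid rule satisfies $\mathrm{pr}\{|C_n(w)|=\infty\}\ge1-\alpha$ for almost every $w$, under every $P$ for which $W$ has a density.*

The proof is in Appendix A.3. The condition on $\varphi$ is the usual identifiability condition of deconvolution. Part (a) covers normal, Laplace, Student, exponential and uniform errors of any positive scale. It allows the regression of $Y$ on $X$ to be nowhere continuous and the distribution of $X$ to be singular. Part (c) with $U=0$ is the classical impossibility theorem. It also rules out conditioning on an additional continuous error free covariate, because $(U,0)$ has no density.

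### 3.4 Efficiency of the prediction

Under (N) we take $m=\max[1,\lfloor n/\{5(\log n)^{1/4}\}\rfloor]$ and $K^\pm=K\pm b_n$, where

$$
K(u)=(2\pi)^{-d}\int_{|t|\le1/h}e^{-it\cdot u}\,dt,\qquad b_n=(2\pi)^{-d}\int_{|t|>1/h}\varphi(t)\,dt .
$$

This is a bracket, since $\|K*k-k\|_\infty\le b_n$ by Fourier inversion.

Under (OS) we take $m=\lfloor n/5\rfloor$ and the bracket constructed in Appendix A.4. In this case we also use $p^*(w)=\sup_{s>0}s^{-d}\mathrm{pr}(|X-w|\le s)$. By the Hardy–Littlewood maximal inequality, $p^*$ is finite almost everywhere under every $P$. None of these tuning choices depends on $P$.

For lower bounds, let $H$ be the distribution on $\mathbb R^d$ with density proportional to $(1+|x|)^{-d-1}$. We use the following condition.

**(C1)** $Y$ has a density, $f_W(w)>0$, and $P\ge\epsilon\,H\otimes P_w$ as measures, for some $\epsilon>0$.

If $P$ satisfies the first two requirements, then $(1-\epsilon)P+\epsilon H\otimes P_w$ satisfies (C1). It has the same $P_w$, and its value of $f_W(w)$ tends to the original one as $\epsilon\to0$. Lower bounds under (C1) thus give local asymptotic minimax bounds at every such $P$, with least favorable distributions that do not move with $n$.

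**Theorem 2.** *Suppose $r(Y)$ has no atoms, and let $f_0,p_0>0$.*

*(a) Under (N), uniformly over all $P$, $w$ and $r$ with $f_W(w)\ge f_0$, the rule of Section 3.2 satisfies*

$$
0\le E\Pi_n-\tau=o(D_n/n),\qquad E(\Pi_n-\tau)^2\le\{1+o(1)\}\frac{\alpha(1-\alpha)}{f_W(w)}\frac{D_n}{n}.
$$

*(b) Under (OS), both $E\Pi_n-\tau$ and $E(\Pi_n-\tau)^2$ are $O(n^{-\beta/(\beta+d)})$, uniformly when $f_W(w)\ge f_0$ and $p^*(w)\le p_0$.*

*(c) Assume (N) and (C1), and fix $r$. Every sequence of rules of the form $\{r\le\widetilde\zeta\}$ that is valid at $w$ and has $E\Pi_n-\tau=O(D_n/n)$ satisfies*

$$
E(\Pi_n-\tau)^2\ge\{1-o(1)\}\frac{\alpha(1-\alpha)}{f_W(w)}\frac{D_n}{n}.
$$

Parts (a) and (b) are proved in Appendix A.4, and part (c) in Appendix A.6. For comparison, the marginal coverage of split conformal prediction with $n$ calibration points has variance about $\alpha(1-\alpha)/n$. For a scalar covariate with normal error, conditioning on $W=w$ inflates this only by the factor $(2\log n)^{1/2}/\{\pi\sigma f_W(w)\}$.

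## 4 Smallest prediction set

We now compare all rules, whatever their shape, through the excess length

$$
R_n=E\min\{|C_n(w)|,n\}-V_w(\tau).
$$

The length is capped because our rule returns $\mathbb R$ with a very small probability. The cap only strengthens the lower bound. We need one regularity condition.

**(C2)** $Y$ has a density and $f_W(w)>0$. There is $\lambda>0$ with $P_w(q>\lambda)=\tau$ such that $s\mapsto|\{q>s\}|$ is continuously differentiable near $\lambda$, with derivative $-\gamma<0$ at $\lambda$.

For example, suppose $q$ is continuously differentiable, vanishes at infinity, and has nonzero slope at each point $y_j$ where it equals $\lambda$. Then (C2) holds with $\gamma=\sum_j|q'(y_j)|^{-1}$.

**Theorem 3.** *Assume (C1) and (C2), and let $R_n^*$ be the infimum of $R_n$ over all rules valid at $w$. Under (N),*

$$
R_n^*=\{1+o(1)\}\,\frac{\alpha(1-\alpha)}{2\lambda^3\gamma f_W(w)}\cdot\frac{(\log n)^{d/2}}{\Gamma(1+d/2)\,(2\pi\sigma^2)^{d/2}\,n}. \tag{7}
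$$

*Under (OS), if $p^*(w)<\infty$, then $R_n^*\asymp n^{-\beta/(\beta+d)}$.*

The proof is in Appendix A.6. The lower bound holds at a single $P$, even for rules designed for that $P$. It is thus the cost of having to remain valid under all other distributions.

To attain the bound we need a good score. Say that $r$ is *ordered by* a function $\widehat q$ if each set $C=\{r\le t\}$ satisfies $\{\widehat q>s\}\subset C\subset\{\widehat q\ge s\}$ for some $s\in[-\infty,\infty]$.

Every $\widehat q$ yields such a score. Arrange the real numbers by decreasing $\widehat q$, break ties by their natural order, and let $r(y)$ be the standard normal probability of the points preceding $y$. Every set $\{r=t\}$ is then null. Otherwise, of three independent standard normal draws from it, one would lie strictly between the other two, although the points between any two of its members form a null set. Hence $r(Y)$ has no atoms whenever $Y$ has a density.

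**Proposition 3.** *Assume (C2), and either (N), or (OS) with $p^*(w)<\infty$. Let the score be ordered by a function $\widehat q$ that depends on the data only through $\mathcal I_0$, and let $r(Y)$ have no atoms. Put $e_n=\|\widehat q-q\|_\infty$ and suppose $Ee_n^6=o(n^{-2})$. With the tuning of Section 3.4,*

$$
R_n\le\frac{E\Pi_n-\tau}{\lambda}+\frac{1+o(1)}{2\lambda^3\gamma}E(\Pi_n-\tau)^2+O(Ee_n^2)+o(1/n).
$$

**Corollary 1.** *Assume (N) and (C2).*

*(a) If the score is as in Proposition 3 with $Ee_n^6=O(m^{-3})$, then $R_n$ is at most the right side of (7).*

*(b) With $a_n=(\log n)^{3/4}$, construct the score as above from*

$$
\widehat p(y)=m^{-1}\sum_{i\in\mathcal I_0}K(w-W_i)\frac{\sin\{a_n(y-Y_i)\}}{\pi(y-Y_i)} .
$$

*Suppose $Y=g_0(X)+\varepsilon$, where $\varepsilon$ is normal with positive variance and independent of $X$. Then $R_n=O\{(\log n)^{2+d/2}/n\}$ for every measurable $g_0$ and every distribution of $X$.*

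Both results are proved in Appendix A.5. Part (a) is a local efficiency statement. A working model that estimates $q$ at the parametric rate gives the optimal constant, and a wrong working model still gives (1). The rule in part (b) uses no knowledge of $g_0$, of the variance of $\varepsilon$, or of the distribution of $X$. In that model $q$ is analytic and vanishes at infinity, so (C2) holds for all but countably many $\alpha$.

## 5 Discussion

The smoothing that makes the regression of $Y$ on $X$ hard to recover also makes prediction from $W$ stable. Under normal error, the smallest conditional prediction set can be approached within logarithmic factors of $1/n$, with guaranteed coverage and no model for the regression function.

Propositions 1 and 2 use additivity only through (3) and $f\le B$. They therefore extend to any known nondifferential error density $f_{W\mid X}$ for which $x\mapsto f_{W\mid X}(w,x)$ can be bracketed by conditional expectations of bounded functions of $W$.

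Some limitations remain. The dimension is fixed. The constants in Step 1 were chosen to keep the proofs short and are conservative, and we have not studied numerical performance. At a particular $P$ that violates (C1), a rule tailored to $P$ may improve on (7), although it cannot do so throughout a neighborhood of $P$. We do not know the best power of the logarithm in Corollary 1(b).

## Appendix

Throughout, $c$ is a positive constant that may change from line to line, and $\mathcal Fg(t)=\int e^{it\cdot u}g(u)\,du$.

Let $Q$ have density $q$, let $s>0$, and let $A=\{q>s\}$. For every set $C$ we have the standard excess mass identity (see, for example, Ohn, 2026)

$$
s(|C|-|A|)=Q(C)-Q(A)+\int_{C\triangle A}|q-s|. \tag{A.1}
$$

Splitting according to whether $|q-s|\le x$ also gives, for every $x>0$,

$$
Q(C\triangle A)\le Q(|q-s|\le x)+(1+s/x)\int_{C\triangle A}|q-s|. \tag{A.2}
$$

### A.1 Proof of Proposition 1

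Condition on $\mathcal I_0$, so that $r$ is fixed. Extend $\mathcal I_2$ to an infinite independent sequence and ignore the check $J>2m$. The actual set contains the resulting one, so it suffices to treat this version. Both $\psi$ and its increments in $t$ are bounded in absolute value by $B$.

If $\mu(1)<3\eta$, Hoeffding's inequality shows that Step 1 is passed with probability at most $e^{-\ell^2/2}\le\alpha$. The rule then returns $\mathbb R$ with probability at least $\tau$, and we are done.

Suppose $\mu(1)\ge3\eta$, which implies $\eta\le B$. Outcomes of $\mathcal I_1$ that fail Step 1 give coverage 1, so condition on an outcome that passes. Define

$$
M(t)=G(t)+\rho-\mu(t),\qquad \zeta_0\le t\le1.
$$

The observations summed in Step 2 form a Poisson process independent of $\mathcal I_3$. Hence $M$ is right continuous, has mean zero, and has independent increments that are also independent of $M(\zeta_0)$. Both $M(t)$ and $M(t)^2-m^{-1}\Sigma((\zeta_0,t])$ are therefore martingales.

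Carry out Step 4 with a uniform variable included in the initial $\sigma$-field. Since $\zeta_1\le\zeta_2$ and $p$ is known at time $\zeta_1$, $\widehat\zeta$ is a bounded stopping time. Optional stopping gives

$$
E\mu(\widehat\zeta)=EG(\widehat\zeta)+\rho,\qquad EM(\widehat\zeta)^2=N^{-1}\mathrm{var}\,\psi(O,\zeta_0)+m^{-1}E\,\Sigma((\zeta_0,\widehat\zeta]). \tag{A.3}
$$

Apply Hoeffding's lemma to $M(\zeta_0)$, and the bound $e^x-1-x\le x^2$ for $|x|\le1$ to the compound Poisson part. This yields

$$
Ee^{sM(1)}\le\exp\{s^2B^2/(2N)+s^2B^2/m\}\le\exp(2s^2B^2/m),\qquad |s|\le m/B. \tag{A.4}
$$

Let $s_0=m\eta/(4B^2)$. Then $s_0\le m/B$ and $1/s_0=4\eta/\ell^2\le\eta$. Since $x_+\le e^{s_0x}/s_0$,

$$
E\{-M(1)-\eta\}_+\le s_0^{-1}\exp(-s_0\eta+2s_0^2B^2/m)=s_0^{-1}e^{-\ell^2/8}\le\rho .
$$

By the choice of $p$,

$$
(1-p)G(\zeta_1)+pG(\zeta_2)=G(\zeta_1)_++p\{G(\zeta_2)-\eta\}. \tag{A.5}
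$$

Either $G(\zeta_2)\ge\eta$ or $\zeta_2=1$, so (A.5) is at least $-\{\eta-G(1)\}_+$. Moreover,

$$
\eta-G(1)=\eta+\rho-\mu(1)-M(1)\le-\eta-M(1).
$$

Thus $EG(\widehat\zeta)\ge-\rho$. By (A.3), $E\mu(\widehat\zeta)\ge0$, and (3) gives $EF(\widehat\zeta)\ge\tau$. ∎

### A.2 Proof of Proposition 2

Since $P_w$ is absolutely continuous with respect to the distribution of $Y$, $F$ is continuous and $F(0)=0$. By (3), $\mu(0)\le-6\eta$ and $\mu(1)\ge6\eta$. Also $\eta\le f\le B$, so $m\ge\ell^2$ and $\mathrm{pr}(J>2m)\le(e/4)^m\le e^{-\ell^2/3}$. We may therefore again use the extended block $\mathcal I_2$.

Let $\mathcal E_1=\{\sup_t|\bar\psi_1(t)-\mu(t)|\le\eta\}$, and write

$$
\psi(O,t)=-\tau K^+(w-W)+(\alpha K^-+\tau K^+)(w-W)\,I\{r(Y)\le t\}.
$$

The first term contributes at most $B/\sqrt m$ to $E\sup_t|\bar\psi_1-\mu|$. The second contributes at most $4B/\sqrt m$, by symmetrization and Doob's inequality for the Rademacher sums arranged in order of the scores. The bounded differences inequality then gives

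$$
\mathrm{pr}(\mathcal E_1^c)\le\exp\{-(\ell-5)_+^2/2\}\le ce^{-\ell^2/8}.
$$

As $f|\Pi_n-\tau|\le B$, the contribution of $\mathcal E_1^c$ is absorbed in the remainder terms. We condition on an outcome of $\mathcal I_1$ in $\mathcal E_1$.

Step 1 is then passed, and $\zeta_0>0$. Almost surely the scores are distinct, so the jumps of $\bar\psi_1$ and of $G$ are at most $B/m\le\eta/2$. It follows that $-5\eta\le\mu(\zeta_0)\le-5\eta/2$.

Let $\mathcal E_2=\{\sup_t|M(t)|\le\eta\}$. By (A.4) and Doob's inequalities, $\mathrm{pr}(\mathcal E_2^c)\le2e^{-\ell^2/8}$ and $E\sup_tM(t)^4\le cB^4$. Since $|G|\le2B+|M|$,

$$
E\{G(\widehat\zeta)^2I(\mathcal E_2^c)\}\le cB^2e^{-\ell^2/16}. \tag{A.6}
$$

On $\mathcal E_2$ we have $G(\zeta_0)\le-3\eta/2<-B/m$ and $G(1)\ge4\eta$. Both levels in Step 3 are therefore crossed by a jump, so

$$
-B/m\le G(\zeta_1)\le0,\qquad \eta\le G(\zeta_2)\le\eta+B/m,\qquad p\le B/(m\eta)\le m^{-1/2}.
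$$

Hence $|\mu(\widehat\zeta)|\le7\eta/2$ on $\mathcal E_2$, and by (3) both $\zeta_0$ and $\widehat\zeta$ lie in the interval $\mathcal T$. This proves (4).

On $\mathcal E_2$, the expression (A.5) is at most $Bm^{-3/2}$. Together with (3), (A.3) and (A.6), this proves (5).

Finally, on $\mathcal E_2$,

$$
(1-p)G(\zeta_1)^2+pG(\zeta_2)^2\le B^2/m^2+9B\eta/(4m)\le3B\eta/m,
$$

while (A.3) gives $EM(\widehat\zeta)^2\le v+2B^2e^{-\ell^2/8}$. By (3), $f|\Pi_n-\tau|\le|M(\widehat\zeta)|+|G(\widehat\zeta)|+\rho+\Delta$. Minkowski's inequality and (A.6) give (6). ∎

### A.3 Proof of Theorem 1

**Part (a).** We first construct brackets. The functions $K*k$, with $K$ continuous and compactly supported, are dense in $C_0(\mathbb R^d)$. Indeed, a finite signed measure annihilating all of them has a Fourier transform that vanishes wherever $\varphi\ne0$. That set is dense, so the measure is zero, and the Hahn–Banach theorem applies.

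Let $\kappa=\sup k$. Let $\chi_j$ be continuous and compactly supported, with values in $[0,1]$ and equal to 1 on $|u|\le j$. Put

$$
g_j^-(u)=\chi_j(u)\inf_x\{k(x)+j|u-x|\},
$$

$$
g_j^+(u)=\chi_j(u)\sup_x\{k(x)-j|u-x|\}+\{1-\chi_j(u)\}\kappa .
$$

Then $0\le g_j^-\le k\le g_j^+\le\kappa$, and $g_j^+-g_j^-\to0$ at each continuity point of $k$. Each $g_j^\pm$ is a constant plus an element of $C_0$, and convolution with $k$ preserves constants. So there are bounded $K_j^\pm$ with

$$
\|K_j^\pm*k-(g_j^\pm\pm1/j)\|_\infty\le1/j.
$$

These form brackets, with gap at most $E(g_j^+-g_j^-)(w-X)+4/j$. By Fubini's theorem, for almost every $w$ the point $w-X$ is almost surely a continuity point of $k$. For such $w$ the gap tends to zero.

Take $m=\lfloor n/5\rfloor$ and let $j=j(n)\to\infty$ so slowly that $B=O(n^{1/4})$. Then $\eta\to0$. By (4), $\Pi_n\to\tau$ in probability for almost every $w$ with $f_W(w)>0$, uniformly over scores for which $r(Y)$ has no atoms.

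If $Y$ has a density, so does $(W,Y)$. Estimate it on $\mathcal I_0$ by a Gaussian kernel estimator with bandwidth $m^{-1/(d+2)}$. A kernel estimator in $\mathbb R^{d+1}$ whose bandwidth $b$ satisfies $b\to0$ and $mb^{d+1}\to\infty$ is consistent in $L_1$ for every density (Devroye, 1983). Let $\widehat P_w$, with density $\widehat q$, be the resulting conditional distribution. Its total variation distance $d_n(w)$ from $P_w$ satisfies $Ed_n(W_{n+1})\to0$.

Construct the score from $\widehat q$ as in Section 4. Suppose $\Pi_n+2d_n<1$. Any $A$ with $P_w(A)\ge\Pi_n+2d_n$ has $\widehat P_w(A)\ge\widehat P_w\{C_n(w)\}$, so $|A|\ge|C_n(w)|$ by the Neyman–Pearson lemma. Therefore

$$
V_w(\Pi_n)\le|C_n(w)|\le V_w(\Pi_n+2d_n).
$$

Continuity of $V_w$ at $\tau$ gives consistency, and Proposition 1 gives validity.

**Part (c).** Let $\nu$ be the distribution of $U$, and fix $n$ and positive integers $j,L$. There is a continuous compactly supported density $g$ such that $\nu*g>j^2$ on a nonempty open set $S$. Otherwise, letting $g$ approach a point mass would show that $\nu$ has a density bounded by $j^2$.

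For $x_0\in\mathbb Q^d$ let

$$
P'=(1-1/j)P+j^{-1}\,g(\cdot-x_0)\otimes\mathrm{Unif}[-L,L].
$$

For $w\in x_0+S$ and every $C$ we have $P'_w(C)\le f_W(w)/j+\min\{1,|C|/(2L)\}$. The two distributions of the sample are within $n/j$ in total variation. Validity under $P'$ thus gives

$$
\tau\le E_P\min\{1,|C_n(w)|/(2L)\}+\{n+f_W(w)\}/j
$$

for almost every $w\in x_0+S$. These countably many sets cover $\mathbb R^d$. Let $j\to\infty$ and then $L\to\infty$.

**Part (b).** By (c), we may assume that $U$ has a bounded density $k$. Let $\overline k(u)$ and $\underline k(u)$ be the limits of the essential supremum and essential infimum of $k$ over balls shrinking to $u$. They are upper and lower semicontinuous respectively, and $\underline k\le k\le\overline k$ almost everywhere. If they agreed almost everywhere, $\overline k$ would be an almost everywhere continuous version of $k$. So they differ on a set of positive measure.

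Under $P$, let $X$ and $Y$ be independent and standard normal. Write $p_X$ for the density of $X$, $Q$ for the distribution of $Y$, and $A=\{q>\lambda\}$ for the central interval with $Q(A)=\tau$. The continuous functions $\overline f=\overline k*p_X$ and $\underline f=\underline k*p_X$ satisfy $\overline f>\underline f\ge0$ everywhere.

Fix $n$, $w_0$ and $\epsilon>0$, and partition $\mathbb R^d$ into cubes of side $\epsilon$. In each cube, spread its $p_X$-mass uniformly over the points $x$ at which $k(w_0-x)$ is within $\epsilon$ of its essential supremum on the cube. Call the resulting density $p^+$, and define $p^-$ in the same way from the essential infimum.

Then $k*p^+(w_0)\ge\overline f(w_0)-\epsilon$ and $k*p^-(w_0)\le\underline f(w_0)+\epsilon$. By continuity,

$$
k*p^+>\overline f-2\epsilon,\qquad k*p^-<\underline f+2\epsilon \tag{A.7}
$$

on a neighborhood of $w_0$. Because mass moves only within cubes,

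$$
\|k*p^\pm-k*p_X\|_1\le\omega(\epsilon):=\sup_{|u|\le\epsilon\sqrt d}\|k(\cdot-u)-k\|_1,
$$

which tends to zero with $\epsilon$.

Under $P'$, let $Y\sim Q$, and let $X$ have density $p^-$ when $Y\in A$ and $p^+$ otherwise. Wherever $k*p^+(w)>0$,

$$
P'_w(C)\le\frac{\tau\,k*p^-(w)}{\tau\,k*p^-(w)+\alpha\,k*p^+(w)}+\frac{Q(C\setminus A)}{\alpha}.
$$

The two distributions of the sample are within $n\omega(\epsilon)$ in total variation. For each $\epsilon$, countably many of the neighborhoods in (A.7) cover $\mathbb R^d$. Apply validity under the corresponding $P'$ and let $\epsilon\to0$ along a sequence. For almost every $w$ we obtain

$$
E_P\,Q\{C_n(w)\setminus A\}\ge\alpha\Big\{\tau-\frac{\tau\underline f(w)}{\tau\underline f(w)+\alpha\overline f(w)}\Big\}>0. \tag{A.8}
$$

This bound does not depend on $n$.

Suppose the rules were consistent, and write $C=C_n(W_{n+1})$. Then $|C|\to|A|$ in probability, so $E\{Q(C)-\tau\}_+\to0$ by (A.1). Validity gives $EQ(C)\ge\tau$, hence $Q(C)\to\tau$ in probability. Now (A.1) and (A.2) give $EQ(C\triangle A)\to0$, which contradicts (A.8). ∎

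### A.4 Proof of Theorem 2(a) and (b)

**Part (a).** We have $\|K\|_\infty=\int K^2=D_n$ and $b_n=O(h^{2-d}/n)=o(D_n/n)$. Thus $B=D_n+b_n$, $\Delta=2b_n$ and $\eta=O(n^{-1/3})$. Proposition 2 applies for large $n$, and (5) with Proposition 1 gives the first assertion.

Write $K(u)=h^{-d}K_1(u/h)$. The Fourier transform of a ball satisfies $K_1(u)^2\le c(1+|u|)^{-d-1}$, so

$$
D_n^{-1}\int\min(1,|u|)K(u)^2du=O\{h\log(1/h)\}.
$$

Since $k$ is bounded and Lipschitz, $\|D_n^{-1}K^2*k-k\|_\infty$ is of the same order. By (2), uniformly in $P$, $w$ and $A$,

$$
E\{K(w-W)^2I(Y\in A)\}=D_n\big[fP_w(A)+O\{h\log(1/h)\}\big].
$$

The same holds with $K^\pm$ or $\alpha K^-+\tau K^+$ in place of $K$.

On $\mathcal T$ we have $F(t)=\tau+O(n^{-1/3})$, and $\alpha^2\tau+\tau^2\alpha=\alpha\tau$. Hence

$$
\sup_{t\in\mathcal T}E\psi(O,t)^2=D_n\{f\alpha\tau+o(1)\},\qquad \Sigma(\mathcal T)=O\{D_nh\log(1/h)\}.
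$$

Since $N/n\to1$ and $n/m\asymp h^{-1/2}$, we get $v=\{1+o(1)\}f\alpha\tau D_n/n$. The other terms in (6) are $o\{(D_n/n)^{1/2}\}$.

**Part (b).** Let $\chi$ be smooth, even, compactly supported and equal to 1 on the unit ball. Define $K_0$ by $\mathcal FK_0(t)=\chi(ht)$. Then

$$
(k-K_0*k)(u)=(2\pi h)^{-d}\int e^{-is\cdot u/h}\{1-\chi(s)\}\varphi(s/h)\,ds .
$$

The function $\{1-\chi(s)\}\varphi(s/h)$ and its derivatives up to order $d+1$ are bounded by $ch^\beta|s|^{-\beta}I(|s|\ge1)$, which is integrable. Integration by parts gives

$$
|k-K_0*k|(u)\le ch^{\beta-d}(1+|u|/h)^{-d-1}.
$$

Let $\Theta$ be the convolution of $(1+|u|)^{-d-1}$ with a nonzero, nonnegative Schwartz function whose Fourier transform has compact support. Then $\Theta(u)\asymp(1+|u|)^{-d-1}$. After multiplying $\Theta$ by a constant, we have $|k-K_0*k|\le h^{\beta-d}\Theta(\cdot/h)$. Define real functions $K^\pm$ by

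$$
\mathcal FK^\pm(t)=\chi(ht)\pm h^\beta\,\mathcal F\Theta(ht)/\varphi(t).
$$

Then $K^\pm*k=K_0*k\pm h^{\beta-d}\Theta(\cdot/h)$, so this is a bracket.

The transforms $\mathcal FK^\pm$ are bounded by $c$ and supported in $|t|\le c/h$. Hence $B=O(h^{-d})$ and

$$
EK^\pm(w-W)^2\le\|k\|_\infty\int(K^\pm)^2=O(h^{-d}).
$$

It follows that $v=O(h^{-d}/n)=O(h^\beta)$, and that $\eta\to0$ because $\beta>d$. Summing over dyadic shells gives

$$
\Delta=2h^{\beta-d}E\,\Theta\{(w-X)/h\}\le ch^\beta p^*(w).
$$

Now apply (5) and (6). ∎

### A.5 Proofs of Proposition 3 and Corollary 1

Let $u(s)=P_w(q>s)$. Under (C2), near $\lambda$ we have $u'(s)=s\,d|\{q>s\}|/ds<0$ and $V_w'\{u(s)\}=1/s$. Therefore

$$
V_w(\tau+x)=V_w(\tau)+\frac x\lambda+\frac{x^2}{2\lambda^3\gamma}+o(x^2),\qquad x\to0. \tag{A.9}
$$

Consider the event that $f|\Pi_n-\tau|\le5\eta+\Delta$ and $e_n$ is below a sufficiently small constant. By (4) and Markov's inequality, its complement has probability $o(n^{-2})$ and contributes $o(1/n)$ to $R_n$.

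On the event, for large $n$, there is $s^*$ near $\lambda$ with $u(s^*)=\Pi_n$. There is also an $s$ with

$$
\{q>s+e_n\}\subset C_n(w)\subset\{q\ge s-e_n\}.
$$

Since $u$ is nonincreasing, and strictly decreasing near $s^*$, this forces $|s-s^*|\le e_n$. So $C_n(w)$ and $\{q>s^*\}$ have equal probability and differ only within $\{|q-s^*|\le2e_n\}$, a set of length at most $ce_n$. By (A.1),

$$
|C_n(w)|\le V_w(\Pi_n)+ce_n^2.
$$

Since $5\eta+\Delta\to0$, Proposition 3 follows from (A.9).

In Corollary 1(a), $Ee_n^2=O(1/m)=o(D_n/n)$, so the claim follows from Theorem 2(a).

For Corollary 1(b), take $\widehat q=\widehat p/f$, which has the same level sets as $\widehat p$. The characteristic function of $(W,Y)$ at $(t,s)$ is bounded in modulus by $\varphi(t)\exp\{-s^2\mathrm{var}(\varepsilon)/2\}$. Fourier inversion gives $\|E\widehat p-fq\|_\infty=O(D_n/n)$. Also

$$
\|\widehat p-E\widehat p\|_\infty\le\frac1{2\pi}\int_{-a_n}^{a_n}\Big|m^{-1}\sum_{i\in\mathcal I_0}K(w-W_i)e^{isY_i}-E\{K(w-W)e^{isY}\}\Big|\,ds .
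$$

For each $s$, the integrand has $L_2$ norm $O\{(D_n/m)^{1/2}\}$. By the Marcinkiewicz–Zygmund inequality it has $L_6$ norm $O(D_nm^{-1/2})$. Minkowski's inequality gives $Ee_n^2=O(a_n^2D_n/m)=O\{(\log n)^{2+d/2}/n\}$ and $Ee_n^6=o(n^{-2})$. Apply Proposition 3. ∎

### A.6 Proofs of Theorem 2(c) and Theorem 3

Write $Q=P_w$ and $\delta=\Pi_n-\tau$. The following lemma also holds along subsequences.

**Lemma 1.** *Assume (C1). Let $C_n$ be valid at $w$, and suppose $EQ\{C_n(w)\triangle A\}\to0$ for a fixed set $A$ with $Q(A)=\tau$.*

*(i) Under (OS), $E\delta+E\delta^2\ge ch^\beta$ for large $n$.*

*(ii) Under (N), if $E\delta+E\delta^2=O(D_n/n)$, then for every $x>0$,*

$$
E\{\delta^2I(|\delta|\le x)\}\ge\{1-o(1)\}\,\alpha\tau D_n/(nf).
$$

*Proof.* Let $\chi\ne0$ be smooth and even, with values in $[0,1]$ and support in $|t|\le b$ for some $b<1$. Define real functions $L$ and $g$ by $\mathcal FL(t)=\chi(ht)$ and $\mathcal Fg(t)=\chi(ht)/\varphi(t)$. Then

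$$
g*k=L,\qquad \int L^2\le L(0)=(2\pi h)^{-d}\int\chi .
$$

Bounding the $L_1$ norms of the derivatives of $\mathcal Fg$ up to order $d+1$ gives

$$
\sup_u(1+|u|)^{d+1}|g(u)|\le\begin{cases}ch^{-2d-1}n^{b^2}&\text{under (N)},\\ ch^{-\beta-d}&\text{under (OS)}.\end{cases} \tag{A.10}
$$

Take $\theta=D_n\log(n)/n$ under (N). Under (OS), take $\theta=\theta_0h^\beta$ with a small constant $\theta_0>0$. Put $a=\theta f/L(0)$ and $z(y)=I(y\in A)-\tau$, and define

$$
P'(dx,dy)=P(dx,dy)-a\,g(x-w)\,z(y)\,dx\,Q(dy).
$$

By (C1) and (A.10), $P'$ is nonnegative for large $n$. Since $\int z\,dQ=0$, it is a probability distribution with the same $f_W$ as $P$. By (2), $dP'_w=(1-\theta z)\,dQ$. Therefore, for every $C$,

$$
P'_w(C)\le Q(C)-\theta\alpha\tau+\theta\,Q(C\triangle A). \tag{A.11}
$$

Under $P$, the density of $(W,Y)$ is $f_O(u,y)=f_Y(y)E\{k(u-X)\mid Y=y\}$. It is continuous in $u$, it satisfies $f_O(w,y)=fq(y)$, and by (C1),

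$$
f_O(u,y)\ge c(1+|u-w|)^{-d-1}q(y).
$$

The likelihood ratio of one observation is $1+\xi$, where $\xi=-aL(W-w)z(Y)q(Y)/f_O(W,Y)$. Since $L$ is a rescaled Schwartz function, $|\xi|\le c\theta$. Moreover,

$$
E\xi^2=a^2\int L(u-w)^2\,\Upsilon(u)\,du,\qquad \Upsilon(u)=\int\frac{z(y)^2q(y)^2}{f_O(u,y)}\,dy .
$$

We have $\Upsilon(u)\le c(1+|u-w|)^{d+1}$, and by dominated convergence $\Upsilon(u)\to\alpha\tau/f$ as $u\to w$. Hence $E\xi^2\le\{1+o(1)\}\theta^2f\alpha\tau/L(0)$.

In both cases $n\theta^2/L(0)\to0$. The likelihood ratio $\Lambda=\prod_{i=1}^n(1+\xi_i)$ of the sample thus satisfies

$$
E(\Lambda-1)^2=(1+E\xi^2)^n-1\le\{1+o(1)\}\,n\theta^2f\alpha\tau/L(0)\to0. \tag{A.12}
$$

In particular, $E[\Lambda Q\{C_n(w)\triangle A\}]\to0$. Validity under $P'$ and (A.11) now give

$$
\{1-o(1)\}\,\theta\alpha\tau\le E(\Lambda\delta). \tag{A.13}
$$

Under (OS), (A.12) is $O(h^\beta)$. Then (A.13) and the Cauchy–Schwarz inequality give $ch^\beta\le E\delta+(h^\beta E\delta^2)^{1/2}$. Since $E\delta\ge0$, this proves (i).

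Under (N), let $\delta_x=\delta I(|\delta|\le x)$. Since $|\delta|\le1$,

$$
E(\Lambda\delta)\le E\delta+\{E(\Lambda-1)^2\,E\delta_x^2\}^{1/2}+3\,\mathrm{pr}(|\delta|>x)+E\{\Lambda I(\Lambda>2)\}.
$$

The first and third terms are $O(D_n/n)=o(\theta)$. For the last term, take $s=n^{1/4}$. The bound $1+\xi\le e^\xi$ and Hoeffding's lemma give

$$
E\{\Lambda I(\Lambda>2)\}\le2^{1-s}E\Lambda^s\le2^{1-s}\exp(cns^2\theta^2)=o(\theta).
$$

Combining these bounds with (A.12) and (A.13) yields $E\delta_x^2\ge\{1-o(1)\}\alpha\tau L(0)/(nf)$. The ratio $L(0)/D_n$ equals $\int\chi$ divided by the volume of the unit ball, and can be made arbitrarily close to 1. This proves (ii). ∎

**Proof of Theorem 2(c).** Choose $t$ with $F(t)=\tau$ and let $A=\{r\le t\}$. The sets are nested, so $Q\{C_n(w)\triangle A\}=|\delta|$. Apply Lemma 1(ii) along any subsequence on which $E\delta^2=O(D_n/n)$. ∎

**Proof of Theorem 3.** The upper bounds follow from Theorem 2(a), (b) and Proposition 3 with $\widehat q=q$.

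For the lower bounds, take any sequence of rules valid at $w$. Let $A=\{q>\lambda\}$ and

$$
\mathcal L=\min\{|C_n(w)|,n\}-V_w(\tau)-\delta/\lambda .
$$

Then $R_n=E\mathcal L+E\delta/\lambda$, and $E\delta\ge0$ by validity. By (A.1) and the inequality $|C_n(w)|\ge V_w(\Pi_n)$, for large $n$,

$$
\mathcal L\ge\min\Big\{1,\ \lambda^{-1}\int_{C_n(w)\triangle A}|q-\lambda|\Big\}\ge\min\big\{1,\ V_w(\tau+\delta)-V_w(\tau)-\delta/\lambda\big\}. \tag{A.14}
$$

By convexity of $V_w$ and (A.9), the right side is at least $c\delta^2$. Hence $E\delta+E\delta^2=O(R_n)$.

It suffices to consider subsequences along which $R_n=O(h^\beta)$ under (OS), or $R_n=O(D_n/n)$ under (N). Condition (C2) implies $Q(q=\lambda)=0$, so (A.14) and (A.2) give $EQ\{C_n(w)\triangle A\}\to0$. Lemma 1 therefore applies.

Under (OS), Lemma 1(i) gives $R_n\ge ch^\beta$.

Under (N), fix $\epsilon\in(0,1)$. By (A.9) and (A.14), there is $x>0$ such that

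$$
\mathcal L\ge\frac{1-\epsilon}{2\lambda^3\gamma}\,\delta^2I(|\delta|\le x).
$$

Lemma 1(ii) then gives

$$
R_n\ge\{1-\epsilon-o(1)\}\frac{\alpha\tau}{2\lambda^3\gamma f}\frac{D_n}{n}.
$$

Since $\epsilon$ is arbitrary, (7) follows. ∎
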